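\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Jord}{Jord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\se}{\mathsf e}
\newcommand{\tY}{\tilde Y}
\newcommand{\one}{\mathbf 1}

\title{Discrete series of odd degree covers\\ of odd general spin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $m$ be odd and let $F$ be a $p$-adic field containing the $m$-th roots of unity. We classify all genuine discrete series, the cuspidal ones included, of the $m$-fold metaplectic covers of the split and non-split odd general spin groups over $F$. The classification is in terms of discrete series of covers of general linear groups. We prove the dimension relation for Jordan blocks, show that every set of $t$ blocks satisfying it belongs to exactly $2^t$ discrete series, and obtain a twisted character identity for these packets. The prime $p$ is arbitrary and may divide $m$. The proof does not use the endoscopic classification for linear groups.
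\end{abstract}

\section{Introduction}

M{\oe}glin and Tadi\'c \cite{MT} described the discrete series of classical $p$-adic groups by three invariants: a set of Jordan blocks, a partial cuspidal support and a sign function. Kim and Mati\'c \cite{KM} did the same for odd general spin groups. Such a description takes the cuspidal representations as given, and it needs information about their reducibility points, known as the Basic Assumption. It does not tell which sets of Jordan blocks occur, or how many representations share one. In particular the dimension relation $\sum a\dim\rho=2n$ is left as a conjecture in \cite{KM}. For linear groups the answers come from the endoscopic theory of Arthur \cite{Ar} and M{\oe}glin \cite{Mo}, which rests on the fundamental lemma and on the stabilization of the twisted trace formula.

Weissman's $L$-group \cite{We} predicts similar answers for covering groups. They are known for the double cover of $Sp_{2n}$, by the theta correspondence \cite{GS}. For covers of higher degree there are results on general linear groups \cite{FK,Zo}, on Iwahori-spherical representations \cite{Sa}, and on epipelagic and depth zero packets of tame covers \cite{Li2,LZ}. We know of no published classification of the whole discrete series for higher covers of orthogonal or spin groups of arbitrary rank. This paper gives one for odd general spin groups and every odd degree.

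The proof has three ingredients. The first is a computation, in two ways, of the leading singularity of a standard intertwining operator. It expands the character of a discrete series in twisted characters of a cover of $GL_{2n}$, with residues of intertwining operators as coefficients. The link between residues and twisted orbital integrals, and the norm map that we use, are due to Shahidi \cite{Sh} and Goldberg--Shahidi \cite{GSh}. The idea of integrating the operator against the Plancherel measure is taken from Beuzart-Plessis \cite{BP}.

The second is a dichotomy: an elliptic twisted character is either stable or has no stable part. Because the degree is odd, stable conjugacy in the cover can be defined by squaring. We prove the dichotomy with a simple twisted trace formula for a single group, in the spirit of \cite{CC}. No two trace formulas are compared, and no test function is transferred.

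The third is the multiplicativity of the residues. Their ratios provide the sign function, and the orthogonality relations then count the members of a packet. Twisted pseudo-coefficients and elliptic norms play a similar part in \cite{Mo}.

We now state the result; the definitions are in Sections 2 and 3. Let $G_n^+$ and $G_n^-$ be the $m$-fold covers of the split and non-split forms of $GSpin_{2n+1}$, with a fixed character of the central $GL_1$. The trivial character gives the covers of $SO_{2n+1}$. Let $L_k$ be the cover of $GL_k$ which occurs in their Levi subgroups. A representation $\delta$ of $L_k$ has \emph{size} $|\delta|=k$. We regard $\Jord(\sigma)$ as a set of discrete series $\delta(\rho,a)$ of the groups $L_k$, all of symplectic type.

\begin{theorem}\label{main}
Let $m$ be odd and $n\ge1$.
\begin{enumerate}[(1)]
\item Every discrete series $\sigma$ of $G_n^\pm$ satisfies
\[\sum_{\delta(\rho,a)\in\Jord(\sigma)}a|\rho|=2n.\]
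\item Let $\Sigma=\{\delta_1,\dots,\delta_t\}$ be any set of symplectic discrete series whose sizes add up to $2n$. The set $\cA(\Sigma)$ of discrete series $\sigma$ of $G_n^+$ and $G_n^-$ with $\Jord(\sigma)=\Sigma$ has $2^t$ elements, half of them on each group. The choice of a member on $G_n^+$ determines a bijection
\[\cA(\Sigma)\longrightarrow\{\pm1\}^\Sigma,\qquad\sigma\mapsto\epsilon_\sigma,\]
such that $\sigma$ is a representation of $G_n^{e(\sigma)}$, where $e(\sigma)=\prod_i\epsilon_\sigma(\delta_i)$.
\item Let $\Theta_\Sigma$ be the twisted character of $\delta_1\times\dots\times\delta_t$. On the elliptic set it is stable, and under the norm map
\[\Theta_\Sigma=\zeta\sum_{\sigma\in\cA(\Sigma)}e(\sigma)\,\Theta_\sigma\]
for a constant $\zeta$ with $|\zeta|=1$.
\item The ratio of formal degrees $d(\sigma)/d(\mathrm{St}^{e(\sigma)})$ is constant on $\cA(\Sigma)$. Here $\mathrm{St}^e$ is the Steinberg representation of the underlying special orthogonal group.
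\item The Basic Assumption holds. If $\sigma$ is cuspidal and $\rho$ is self-dual cuspidal, the reducibility point $x=x(\rho,\sigma)$ lies in $\frac12\mathbb Z$, and $\delta(\rho,a)\in\Jord(\sigma)$ exactly for the positive $a$ among $2x-1,2x-3,\dots$.
\end{enumerate}
\end{theorem}

The dual group of these covers is $GSp_{2n}$, so $2^t$ is the predicted size of a packet. For $m=1$ we obtain a new proof of known results. We do not attach Galois representations to the representations of $L_k$, we do not compare $\epsilon_\sigma$ with the sign function defined by Jacquet modules, and we do not treat even $m$.

Section 2 contains preliminaries. Residues are studied in Section 3 and stability in Section 4. Theorem \ref{main} is proved in Section 5.

\section{Preliminaries}

Let $\varpi$ be a uniformizer of $F$, $q$ the order of the residue field, and $\psi$ a non-trivial additive character. Fix a faithful character $\iota$ of $\mu_m\subset F$ and a character $\omega$ of $F^\times$. After a twist by an unramified character of the spinor norm, we may assume that $\omega$ has finite order.

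For a quadratic space $U$, pull back the $m$-fold Matsumoto cover of $SL(U)$ to $GSpin(U)$. This gives a central extension of $SO(U)$ by $F^\times\times\mu_m$. Its push-out $G(U)$ by $\omega\iota$ is an extension of $SO(U)$ by a finite group $\Omega\subset\mathbb C^\times$. Representations are genuine, test functions are anti-genuine, and integrals are taken over the underlying linear groups. Unipotent radicals lift canonically. So do small elements: $\exp A$ denotes the $|\Omega|$-th power of any lift of $\exp(A/|\Omega|)$. Deep congruence subgroups are lifted in this way, and their lifts agree on intersections.

Let $V_n^+$ and $V_n^-$ be the split and non-split spaces of dimension $2n+1$ and discriminant $1$, and put $G_n^e=G(V_n^e)$. We write $\one_0$ and $\one_1$ for the genuine character of $G(V)=\Omega$ when $V=0$ and $V=V_0^+$. Let $W=F^k$ and let $L_k\subset G(W\oplus W^*)$ be the preimage of $GL(W)$.

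If $U=U_1\perp U_2$, then $O(U_2)$ and $-1_{U_1}$ act trivially on $G(U_1)$. This is clear in the Clifford algebra, and it holds in the metaplectic cover because $SL(U_1)$ is perfect. Hence the blocks of a Levi subgroup $L_{k_1}\cdots L_{k_r}G(V)$ commute. The Weyl group acts on their representations by permutations and by an involution $\pi\mapsto\pi^\theta$ which does not depend on $V$. We call $\pi$ \emph{self-dual} if $\pi^\theta\cong\pi$.

We use the Bernstein centre, the geometric lemma, Casselman's criterion, the Langlands classification and the Plancherel formula for covers \cite{FP,BJ,Li1}. We also need the following facts. Here $D$ is the Weyl discriminant, and $\mu$ is the inverse of the composite of two opposite standard intertwining operators.

\begin{enumerate}[(a)]
\item \cite{Li1} Characters are locally integrable and $|D|^{1/2}\Theta_\sigma$ is locally bounded. Characters of discrete series of $G_n^e$ are orthonormal on the elliptic set.
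\item \cite{Li1} Standard operators and $\mu$-functions factor into those of corank one. At a discrete series $\tau$ of a maximal Levi subgroup, the standard operator is an isomorphism if $\mu(\tau)\neq0$. If $\mu(\tau)=0$, then the zero is double, the operator has a simple pole, and the non-trivial Weyl element fixes $\tau$. If the stabilizer of a discrete series of any Levi subgroup is generated by such reflections, the induced representation is irreducible.
\item \cite{FS} On the unramified twists of a cuspidal representation of a maximal Levi subgroup, in a suitable coordinate $z$,
\[\mu=c\,\frac{(1-z)(1-z^{-1})(1+z)(1+z^{-1})}{(1-q_1z)(1-q_1z^{-1})(1+q_2z)(1+q_2z^{-1})},\qquad c>0,\quad q_1,q_2\geq1 .\]
\item \cite{KLZ,Zo} As $m$ is odd, $L_k$ is a push-out of a Kazhdan--Patterson cover. For unitary cuspidal $\rho$ we have $\mu(\rho\otimes\rho)=0$, and $\rho|\det|^s\times\rho$ reduces at a unique $s=s_\rho>0$. Put $\rho_x=\rho|\det|^{xs_\rho}$. The discrete series of the groups $L_k$ are the segment representations $\delta(\rho,a)\subset\rho_{(a-1)/2}\times\dots\times\rho_{(1-a)/2}$, and these have the usual Jacquet modules.
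\end{enumerate}

It follows that for discrete series $\mu(\delta\otimes\delta')=0$ if and only if $\delta\cong\delta'$. So products of discrete series are irreducible, and a tempered representation of $L_k$ is determined by its cuspidal support. For $\sigma$ cuspidal and $\rho$ self-dual cuspidal, (c) says that the divisor of $\mu(\rho_x\otimes\sigma)$ on the real line is $2[0]-[x_0]-[-x_0]$ for a unique $x_0=x(\rho,\sigma)\ge0$.

\begin{definition}
For a discrete series $\sigma$ of $G(V)$, let $\cP(\sigma)$ be the set of discrete series $\delta$ of the groups $L_k$ with $\mu(\delta\otimes\sigma)=0$. We call $\delta$ \emph{symplectic} if $\delta\in\cP(\one_0)$ and \emph{orthogonal} if $\delta\in\cP(\one_1)$. For $\dim V$ odd, $\Jord(\sigma)$ is the set of symplectic members of $\cP(\sigma)$.
\end{definition}

Thus $\Jord(\sigma)$ consists of the symplectic $\delta$ with $\delta\rtimes\sigma$ irreducible, as in \cite{MT,KM}. A symplectic $\delta$ has even size, by (b).

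\begin{lemma}\label{calc}
Let $\rho$ be self-dual cuspidal, and let $\sigma$ be a discrete series with cuspidal support $\tau_1,\dots,\tau_l,\sigma_c$. Let $n_\rho(x)$ be the multiplicity of $\rho_x$ in $\tau_1,\tau_1^\theta,\dots,\tau_l,\tau_l^\theta$. Put $p_\sigma(a)=1$ if $\delta(\rho,a)\in\cP(\sigma)$, and $p_\sigma(a)=0$ otherwise.
\begin{enumerate}[(1)]
\item $p_{\sigma_c}(a)=0$ if and only if $a\in2x(\rho,\sigma_c)+1+2\mathbb Z_{\ge0}$.
\item $p_\sigma(a)=p_{\sigma_c}(a)+n_\rho(\frac{a-1}2)-n_\rho(\frac{a+1}2)$.
\item $p_\sigma$ determines the order $o(x)$ of $\mu(\rho_x\otimes\sigma)$ at every $x\in\frac12\mathbb Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i,j$ run over $\frac{1-a}2,\dots,\frac{a-1}2$. The order $2p_\sigma(a)$ of $\mu$ at $\delta(\rho,a)\otimes\sigma$ is $\sum_io(i)$ plus the order of $\prod_{i<j}\mu(\rho_{i+s}\otimes\rho_{-j-s})$ at $s=0$. The latter is $2$ for even $a$ and $0$ for odd $a$. Since $o$ is even, (3) follows. Moreover $o(x)$ is the corresponding order for $\sigma_c$ plus $2n_\rho(x)-n_\rho(x-1)-n_\rho(x+1)$. Summing over $i$ gives (1) and (2).
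\end{proof}

From now on $k$ is even. Let $T_k\subset G(W\oplus W^*)$ be the set of elements that interchange $W$ and $W^*$, and put $L_k^+=L_k\cup T_k$. We say that $\tY\in T_k$ lies over the bilinear form $Y=\tY^{-1}|_W:W\to W^*$. Put $y=-Y^{-1}Y^*$, so that $\tY^2$ lies over $-y\in GL(W)$. Let $P_Y$ be the characteristic polynomial of $y$.

We call $Y$ \emph{regular} if $P_Y$ is separable. Then $E=F[y]$ is an \'etale algebra with the involution $y\mapsto y^{-1}$ and fixed algebra $E_0$. The centralizer of $Y$ is the norm one torus $E^1$, and $Y$ is \emph{elliptic} if $E^1$ is compact. The conjugacy classes with the same polynomial are those of the forms $Yc$, $c\in E_0^\times/NE^\times$.

Let $\kappa$ be the product of the sign characters of the non-trivial factors of $E_0^\times/NE^\times$. The form $-(Y+Y^*)$ embeds in exactly one space $V_{k/2}^{\se(Y)}$. Replacing $Y$ by $Yc$ preserves its discriminant and multiplies its Weil index by $\kappa(c)$. Hence $\se(Yc)=\kappa(c)\se(Y)$.

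A regular $Y$ is \emph{good} if $y\in E^{\times m}$.

\begin{lemma}\label{good}
If $Y$ is not good, then $E^1$ does not centralize $\tY$. A regular $Y$ is good if and only if $\tY\in\Omega\,\tY_0^m$ for some $\tY_0\in T_k$. In this case $E^\times$ centralizes $\tY^2$.
\end{lemma}

\begin{proof}
By \cite[\S0.1]{KP}, the commutator on $E^\times$ is $(b,b')_E^{\pm2}$, where $(\ ,\ )_E$ is the $m$-th Hilbert symbol. If $E^1$ centralizes $\tY$, then $(b,y)_E^2=(b/\bar b,y)_E=1$ for all $b\in E^\times$, so $Y$ is good. If $Y$ is good, then $-y=b^m$ with $b\in E^1$, because $m$ is odd. Take $\tY_0=\tY\tilde b^{(1-m)/2}$. The remaining assertions are clear.
\end{proof}

So genuine and anti-genuine class functions vanish at regular elements that are not good. Let $Y,Y'$ be good with $P_Y=P_{Y'}$, and represent $\tY$ by a pair $(Y_1,Y_2)$ in the general spin group and the metaplectic cover. Define its \emph{transport} $(Y_1',Y_2')$ over $Y'$ by two conditions:
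\begin{itemize}
\item $Y_1'$ is conjugate to $Y_1$ under $GL_k(\bar F)$;
\item $Y_2'^{\,2}$ is conjugate to $Y_2^2$ under $GL_k(F)$.
\end{itemize}
The first determines a unique, hence rational, $Y_1'$, because the centralizer of $Y$ is connected. The second determines a unique $Y_2'$, by Lemma \ref{good} and because squaring is bijective on $\mu_m$. Transport is transitive, extends conjugation and commutes with $\Omega$.

Let $\tY_c$ be the transport of $\tY$ to $Yc$. For a genuine or anti-genuine class function $\Phi$, let $\Phi^+(\tY)$ and $\Phi^-(\tY)$ be the averages over $c$ of $\Phi(\tY_c)$ and of $\kappa(c)\Phi(\tY_c)$. We call $\Phi$ \emph{stable} if $\Phi=\Phi^+$, and \emph{antistable} if $\Phi=\Phi^-$. Multiplication by $\se$ exchanges the two properties.

On the elliptic classes put $\langle\Phi,\Phi'\rangle=\int|D_T(Y)|\,\Phi\overline{\Phi'}\,dY$. Here $D_T(Y)$ is the determinant of $1-\mathrm{Ad}\,Y$ on $\mathfrak{gl}_k/\mathrm{Lie}\,E^1$, and $dY$ is given locally by the Haar measure of mass one on $E^1$. The maps $\Phi\mapsto\Phi^\pm$ are orthogonal projections with orthogonal images.

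We write $O_f$ for the orbital integrals of a test function $f$ on $T_k$. We call $f$ \emph{cuspidal} if its constant terms along proper parabolic subspaces are killed by all invariant distributions. Properly induced twisted characters then vanish on $f$, the function $O_f$ vanishes at non-elliptic regular elements, and $\int f\Phi=\langle\Phi,\overline{O_f}\rangle$.

For each self-dual irreducible $\pi$, fix an extension to $L_k^+$, and let $\Theta_\pi$ be its character on $T_k$. A \emph{parameter} is a set $\Pi=\{\delta_1,\dots,\delta_t\}$ of distinct self-dual discrete series whose total size $|\Pi|=k$ is even. We also write $\Pi$ for $\delta_1\times\dots\times\delta_t$. It is called symplectic, or orthogonal, if all its members are.

\begin{lemma}\label{pseudo}
Let $\Pi$ be a parameter with $t$ members.
\begin{enumerate}[(1)]
\item There is a cuspidal $f_\Pi$ such that, on the elliptic set, $\Theta_\Pi$ is the function $\overline{O_{f_\Pi}}$.
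\item $\Theta_\Pi(f_\Pi)=2^t$, and $\Theta_\pi(f_\Pi)=0$ if $\pi$ and $\Pi$ have different cuspidal supports.
\item If $\pi$ and $\Pi$ have the same cuspidal support, then $\Theta_\pi$ is a multiple of $\Theta_\Pi$ on cuspidal functions.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $L_k^+$ acts properly and cocompactly on the extended building of $GL_k$. The invariants of $\Pi$ under deep congruence subgroups give a finite resolution of $\Pi$ by representations compactly induced from finite-dimensional representations of compact open subgroups \cite{SS,MS}. Let $f$ be its Euler--Poincar\'e function, and put $f_\Pi=2f|_{T_k}$. Then
\[\Theta_\pi(f_\Pi)=\sum_i(-1)^i\tr\big(\theta\mid\Ext^i_{L_k}(\Pi,\pi)\big).\]
An elliptic $\tY$ stabilizes finitely many facets, and $\overline{O_{f_\Pi}(\tY)}$ is the Lefschetz sum over them. The resolution remains exact on finite convex subcomplexes \cite{MS}, so the Hopf trace formula identifies this sum with $\Theta_\Pi(\tY)$.

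For cuspidality we argue as in \cite{Da}. By Mackey's formula, the constant term of $f$ is the Hattori--Stallings rank of the Jacquet module $\tau$ of $\Pi$, taken as a representation of a proper twisted Levi subgroup. This subgroup surjects onto $\mathbb Z$, and there is an exact sequence $0\to\tau\otimes\mathbb C[\mathbb Z]\to\tau\otimes\mathbb C[\mathbb Z]\to\tau\to0$. So the rank is zero. This proves (1).

We next compute $\mathcal E^i=\Ext^i(\delta,\delta)$ for a segment representation $\delta$. We claim that it has dimension one for $i=0,1$ and is zero otherwise. This is clear for cuspidal $\delta$. In general there are exact sequences
\[0\to\delta\to\rho'\times\delta'\to\tau\to0,\qquad0\to\tau\to\delta'\times\rho'\to\delta\to0,\]
where $\rho'$ is the top of the segment. By Frobenius reciprocity and induction, $\Ext^*(\delta,\delta'\times\rho')=0$ and $\Ext^*(\delta,\rho'\times\delta')=\Lambda^*\mathbb C^2$. We obtain exact sequences $\mathcal E^{i-2}\to\mathcal E^i\to\Lambda^i\mathbb C^2\to\mathcal E^{i-1}\to\mathcal E^{i+1}$. As $\mathcal E^i=0$ for large $i$, the claim follows.

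The Jacquet module of $\Pi$ has exactly one constituent with the cuspidal support of $\delta_1\otimes\dots\otimes\delta_t$. Hence $\Ext^*(\Pi,\Pi)$ is the exterior algebra on the $t$ infinitesimal unramified twists. Since $\theta$ negates each of them, (2) follows.

By the Langlands classification, $\Theta_\pi$ is a combination of twisted characters of self-dual standard modules with the same cuspidal support. Each of these, except $\Pi$, is induced from a proper $\theta$-stable parabolic subgroup. This gives (3).
\end{proof}

When $\Theta_\Pi$ is used as a function, it is always restricted to the elliptic set.

\section{Invariants of discrete series I: residues of intertwining operators}

Let $P=MN$ be the stabilizer of $W^*$ in $G(W^*\oplus V\oplus W)$. The elements of $N$ are the pairs $u=(X,Y)$, where $X:W\to V$ and $Y:W\to W^*$ satisfy $Y+Y^*=-X^*X$. We use the measure $du=dX\,dZ$, where $Z=Y-Y^*$, built from fixed measures on $V$ and $F$. On the open set $N'$ where $Y$ is invertible,
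\begin{equation}\label{bruhat}
u=\bar u_1\,\tY^{-1}\tilde g\,\bar u_2,\qquad g=1+XY^{-1}X^*\in SO(V),\qquad\bar u_1,\bar u_2\in\bar N .
\end{equation}
The pair $(\tY,\tilde g)$ is determined up to the diagonal action of $\Omega$, and it depends $M$-equivariantly on $u$. Up to sign, $\bar u_2$ has coordinates $(XY^{*-1},Y^{-1})$. The characteristic polynomial of $g$ is $(T-1)^{\dim V-k}P_Y(T)$. The measure $d^*u=|\det Y|^{-(k+\dim V-1)/2}du$ is $M$-invariant.

Fix $w\in T_k$ over the identity matrix, and transport the measure on $N$ to $\bar N$ by $w$. Fix a symplectic form $J$, and let $\tilde J$ be its lift given by \eqref{bruhat} for $u=(0,J)$ and $\tilde g=1$.

\begin{lemma}\label{norm}
Let $k=2n$. The norm map $\tY\mapsto\tilde g$ is a bijection from the regular classes of $T_k$ with $\se(Y)=e$ to the classes of $G_n^e$ with distinct eigenvalues. It preserves the elliptic inner products. For small $A\in\mathfrak{sp}(J)$ it takes $\tilde J\exp A$ to $\exp B$, where the non-zero eigenvalues of $B$ are those of $2A$.
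\end{lemma}

\begin{proof}
Given $Y$, Witt's theorem determines $X$ up to $SO(V)$. Given $g$, the map $X$ is an isomorphism onto the image of $g-1$. It is unique up to $GL(W)$ and determines $Y$.

Over $\bar F$, write $Y=Jb$ with $b$ in a maximal torus of $Sp(J)$. Then $\mathrm{Ad}\,J$ is $1$ on $\mathfrak{sp}(J)$ and $-1$ on its complement. Computing on root spaces gives $|D_T(Y)|=|2|^n|D(g)|$. On $E^1$ the norm map is squaring, with Jacobian $|2|^n$. So the inner products agree. The last assertion follows from the continuity of \eqref{bruhat} at $(0,J)$.
\end{proof}

We use this map to regard class functions on $G_n^e$ as functions on $T_{2n}$, equal to zero where $\se\ne e$.

Let $\sigma$ be a discrete series of $G(V)$, let $v$ be a unit vector, and put $\phi(g)=\langle\sigma(g)v,v\rangle$. Choose a central $a\in L_k$ that contracts $\bar N$ and satisfies $waw^{-1}=a^{-1}$. Let $\chi$ be the characteristic function of the elements of $\bar N$ with integral coordinates. Put
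\[\chi_j(u)=\chi(a^j\bar u_2a^{-j}),\qquad I_j(f)=\int_{N'}f(\tY)\phi(\tilde g)\chi_j(u)\,d^*u .\]
In the next two propositions we assume that
\begin{equation}\label{range}
\dim V\le1,\qquad\text{or}\qquad\dim V=2n+1\ \text{ and }\ k\in\{2n,2n+2\}.
\end{equation}
Let $N''\subset N'$ be the open set where $S=X^*X$ has rank $\min(k,\dim V)$. The group $SO(V)$ acts freely on it.

\begin{proposition}\label{geom}
The limit $\cD_\sigma(f)=\lim_jI_j(f)$ exists, and
\[\cD_\sigma(f)=d(\sigma)^{-1}\int_{SO(V)\backslash N''}f(\tY)\Theta_\sigma(\tilde g)\,d^*u ,\]
where the integral converges absolutely. In particular $\cD_\sigma$ is invariant. If $k=2n$, there is a constant $\alpha_\sigma>0$ with $\int_{T_k}f\,\Theta_\sigma=\alpha_\sigma\cD_\sigma(f)$.
\end{proposition}

\begin{proof}
If $\dim V\le1$, the set of $u$ with $Y\in\supp f$ is compact, and the result is clear. Assume $n\geq1$. The letter $C$ denotes constants that may change from line to line.

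\medskip\noindent\emph{Claim 1. For small $\varepsilon>0$, the function $|D(g)|^{-1/2-\varepsilon}$ is integrable over the part of $SO(V)\backslash N''$ where $Y\in\supp f$.}

The quotient of $dX$ by $SO(V)$ comes from a $GL(W)$-semi-invariant volume form on the symmetric matrices of the given rank. By homogeneity, this form is a multiple of $dS$ if $k=2n$, and of $dS/d(\det S)$ if $k=2n+2$. In the first case the quotient measure is therefore a multiple of the invariant measure on $T_k$. This accounts for the last assertion of the proposition.

On every maximal torus, the measure $|P(-1)|^{-1/2}dP$ on characteristic polynomials pulls back to a multiple of $|D(g)|^{1/2}dg$. Normalized orbital integrals on the space of forms are bounded, by descent to Lie algebras \cite{HC}. Hence, for any even $k$, the image under $Y\mapsto P_Y$ of the invariant measure on $\supp f$ has density $O(|P(-1)|^{-1/2})$.

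If $k=2n+2$, our measure is, up to a bounded factor, the Gelfand--Leray measure on the hypersurface $P_Y(1)=0$. Outside a null set of this hypersurface, $Y=Y'\perp Y''$, where $Y'$ is regular and $Y''$ is binary with symmetric part of rank one. At such points $Y\mapsto P_Y$ is a submersion. Fatou's lemma then gives the same bound for the density on the hyperplane $P(1)=0$. In both cases the claim reduces to the local integrability of $|D|^{-\varepsilon}$ on tori.

\medskip\noindent\emph{Claim 2. Let $\mathbf e_l$ be the projection on the invariants of the principal congruence subgroup $K_l$. There is $\varepsilon_0>0$ such that}
\[\int_{\|x\|>R}\|\mathbf e_l\sigma(x)v\|^2dx\ll q^{Cl}R^{-\varepsilon_0}.\]

We have $\dim\sigma^{K_l}\ll q^{Cl}$. Choose $b_i$ central in the $i$-th standard maximal Levi subgroup and contracting the corresponding unipotent radical $N_i$. Let $\delta_0$ be the modulus of the minimal parabolic subgroup. By the Cartan decomposition it suffices to bound
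\[\varphi(b)=\delta_0(b)^{-1/2}\langle\sigma(b)v',v''\rangle,\qquad b=\prod b_i^{j_i},\quad j_i\ge0,\]
for finitely many $v'$ and all unit vectors $v''\in\sigma^{K_l}$. Schur orthogonality gives $\varphi\ll q^{Cl}$.

By Casselman's criterion there is a polynomial $p_i$, with roots in the open unit disc, such that $p_i(\delta_0(b_i)^{-1/2}\sigma(b_i))v'$ has average zero over some compact subgroup of $N_i$. If $j_i\ge Cl$, then $b$ conjugates this subgroup into $K_l$. In that range $\varphi$ satisfies the recurrence $p_i$ in the variable $j_i$. Hence $\varphi(b)\ll q^{Cl-\varepsilon\max j_i}$ for some $\varepsilon>0$, which proves the claim.

\medskip
Maximal lattices in $V$ are conjugate. So for large $R_0$ the compact open set $\mathcal K=\{u:Y\in\supp f,\ \|X\|\le R_0\}$ meets every relevant $SO(V)$-orbit. Put $\beta(u)=1_{\mathcal K}(u)/\int1_{\mathcal K}(xu)\,dx$, a bounded function on $N''$. Then
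\[I_j(f)=\int_{\mathcal K}f(\tY)\beta(u)\int_{SO(V)}\phi(x\tilde gx^{-1})\chi_j(xu)\,dx\,d^*u .\]
For large $j$, the factor $\chi_j(xu)$ imposes just the condition $\|xXY^{*-1}\|\le R$, where $R=R_j\to\infty$.

Let $\Delta(u)$ be the largest absolute value of a minor of $S$ of size $\min(k,\dim V)$. On $\mathcal K$ we have
\begin{equation}\label{compare}
\|xX\|\ll\|x\|\ll\Delta^{-C}\|xX\| .
\end{equation}
For $k=2n+2$, use a right inverse of $X$. For $k=2n$, note also that the orthogonal projection on the line $(xXW)^\perp$ is $1-xXS^{-1}(xX)^*$.

By \eqref{compare}, the functions $\beta(u)$ and $\chi_j(xu)$ are constant on balls of radius $c\Delta^C$, with $c>0$ independent of $x$ and $j$. The map $u\mapsto g$ is a submersion on $N''$. Indeed, varying $Z$ gives $\mathfrak{so}(XW)$, and for $k=2n$ conjugation gives the remaining directions. By the Nullstellensatz its differential has a right inverse of norm $O(\Delta^{-C})$ on $\mathcal K$. By Hensel's lemma, the image of the measure on one of these balls is therefore bi-invariant under some $K_l$ with $q^l\ll\Delta^{-C}$.

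Split $\mathcal K$ into $\mathcal K_1=\{\Delta\ge R^{-\varepsilon}\}$ and its complement $\mathcal K_2$. The contribution of $\mathcal K_1$ is
\[\int\langle\sigma(h_x)\sigma(x)^{-1}v,\sigma(x)^{-1}v\rangle\,dx .\]
Here the $h_x$ are measures of bounded mass, bi-invariant under $K_l$ with $q^l\ll R^{C\varepsilon}$, and independent of $x$ for $\|x\|\le cR$. By Schur orthogonality and Claim 2, this contribution equals
\[d(\sigma)^{-1}\int_{\mathcal K_1}f(\tY)\beta(u)\Theta_\sigma(\tilde g)\,d^*u+O(R^{C\varepsilon-\varepsilon_0}).\]
For small $\varepsilon$ it has the required limit, by Claim 1 and (a).

On $\mathcal K_2$, the inner integral is supported on $\|x\|\ll R\Delta^{-C}$. This set meets each coset of the centralizer of $g$ in volume $O(\log(R/\Delta)^n)$. The orbital integrals of $|\phi|$ are $O(|D(g)|^{-1/2})$, as for any Schwartz function \cite{Cl}. So $\mathcal K_2$ contributes at most a multiple of
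\[\int_{\mathcal K_2}\log(R/\Delta)^n|D(g)|^{-1/2}\beta(u)\,d^*u .\]
A small negative power of $\Delta$ is integrable on $\mathcal K$. By Claim 1 and H\"older's inequality, the last integral tends to zero.
\end{proof}

Let $\cM(\pi):I_{\bar P}(\pi\otimes\sigma)\to I_P(\pi\otimes\sigma)$ be the standard operator. Choose a base point $\delta$ on each circle of unitary unramified twists of discrete series, in such a way that $\theta$ permutes the base points. Parametrize the circle bijectively by $z\mapsto\delta[z]$, so that $a$ acts on $\delta[z]$ by a constant times a positive power of $z$. Then $\delta[z]^\theta=\delta^\theta[z^{-1}]$. On the family $\pi_z=\delta_1[z_1]\times\dots\times\delta_r[z_r]$, put
\[Q(z)=\prod_{i\le j,\ \delta_j=\delta_i^\theta}(1-z_iz_j).\]
By (b), the operator $Q(z)\cM(\pi_z)$ is regular on the unitary torus.

Suppose that $\pi_z$ is a parameter $\Pi$, of any even size. The only factors of $Q$ that vanish at $z$ are the $1-z_i^2$. If $\Pi\not\subset\cP(\sigma)$, then $Q\cM$ vanishes at $z$. Otherwise, by (b), it is a composite of isomorphisms and $\Pi\rtimes\sigma$ is irreducible. So we can define a scalar $r_\sigma(\Pi)$ by
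\begin{equation}\label{res}
(Q\cM\varphi)(x)=r_\sigma(\Pi)\,\Pi(w)^{-1}\varphi(wx),\qquad\text{and}\qquad r_\sigma(\Pi)\neq0\iff\Pi\subset\cP(\sigma).
\end{equation}

\begin{proposition}\label{spec}
There are constants $c(\Pi)>0$, independent of $V$ and $\sigma$, such that for every cuspidal $f$
\[\cD_\sigma(f)=\sum_{|\Pi|=k}c(\Pi)\,r_\sigma(\Pi)\,\Theta_\Pi(f).\]
\end{proposition}

\begin{proof}
Put
\[A_j(\pi)=\int_{N'}\pi(\tY^{-1}w^{-1})\phi(\tilde g)\chi_j(u)\,d^*u,\qquad\pi(f^w)=\int_{T_k}f(x)\pi(wx)\,dx .\]
The operator $A_j(\pi)$ is obtained by applying $\cM(\pi)$ to sections supported on $\bar Pw\bar N$, evaluating at $1$ and pairing with $v$. Conjugation by $a^j$ shows that $A_j(\pi)=\omega_\pi(a)^{-2j}A_0(\pi)$, where $\omega_\pi$ is the central character. By Plancherel inversion on $L_k$,
\[I_j(f)=\int\omega_\pi(a)^{-2j}\tr\big(A_0(\pi)\pi(f^w)\big)\,d\pi .\]
Here the tempered spectrum is shifted by a small power of $|\det|$ into the region $|z_i|<1$, where $A_0$ converges absolutely. Only finitely many families contribute.

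Consider a family in which the base point $\delta$ occurs $d_\delta$ times. Its Plancherel density is the Weyl density of $\mathbf U=\prod_\delta U(d_\delta)$ times a positive analytic function $p(z)$. The function
\[\ell_z(f)=\tr\big(Q(z)A_0(\pi_z)\pi_z(f^w)\big)\]
is analytic and symmetric. So $p(z)\ell_z(f)$ is a smooth class function on $\mathbf U$. Expand $Q^{-1}$ by the identities of Littlewood and Cauchy,
\[\prod_{i\le j}(1-z_iz_j)^{-1}=\sum_\lambda s_{2\lambda}(z),\qquad\prod_{i,j}(1-z_iz'_j)^{-1}=\sum_\lambda s_\lambda(z)s_\lambda(z'),\]
and move each term back to the unitary torus. In this way $\omega_\pi(a)^{-2j}Q^{-1}$ becomes a sum of distinct irreducible characters of $\mathbf U$, up to a constant of modulus one.

If $d_\delta\ne d_{\delta^\theta}$ for some $\delta$, these characters leave every finite set as $j\to\infty$, and the contribution tends to zero. Otherwise the constant is $1$. The characters then increase to the set of all those whose representation has a vector fixed by
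\[H=\prod_{\delta=\delta^\theta}O(d_\delta)\times\prod_{\{\delta\ne\delta^\theta\}}\{(x,\bar x):x\in U(d_\delta)\},\]
and such a vector is unique up to a scalar. By the Peter--Weyl theorem,
\[\cD_\sigma(f)=\sum_{\text{families}}\int_H\ell_z(f)\,p(z)\,dz .\]

The distribution $\cD_\sigma$ is invariant. The Bernstein centre acts on test functions, commuting with conjugation. It gives a self-adjoint algebra of functions that separates tempered representations. By the Stone--Weierstrass theorem and continuity, each $\ell_z$ with $z\in H$ is invariant. It is therefore a multiple of $\Theta_{\pi_z}$.

If $\pi_z$ is not a parameter, it has the form $\tau\times\pi'\times\tau^\theta$, and $\ell_z$ kills cuspidal functions. The points of $H$ that give a fixed parameter $\Pi$ form a connected component of $H$. There $\ell_z=r_\sigma(\Pi)\Theta_\Pi$, by \eqref{res}.
\end{proof}

Let $\sigma$ be a discrete series of $G_n^\pm$. Apply both propositions to functions supported on the elliptic set, and then to $f_\Pi$ with $|\Pi|=2n$. We get
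\begin{align}
\Theta_\sigma&=\alpha_\sigma\sum_{|\Pi|=2n}c(\Pi)r_\sigma(\Pi)\,\Theta_\Pi\quad\text{as distributions on the elliptic set},\label{expand}\\
\langle\Theta_\sigma,\Theta_\Pi\rangle&=2^{\#\Pi}\alpha_\sigma c(\Pi)\,r_\sigma(\Pi).\label{pair}
\end{align}

\begin{lemma}\label{mult}
Let $\sigma,\sigma_0$ be discrete series of the groups $G_n^\pm$ with $\cP(\sigma)=\cP(\sigma_0)$. On parameters contained in this set, put $\eta=r_\sigma/r_{\sigma_0}$. Then
\[\eta(\Pi_1\sqcup\Pi_2)=\eta(\Pi_1)\eta(\Pi_2),\qquad\eta(\Pi)^2=\prod_{\delta\in\Pi}\lim_{s\to0}\frac{\mu(\delta|\det|^s\otimes\sigma_0)}{\mu(\delta|\det|^s\otimes\sigma)} .\]
\end{lemma}

\begin{proof}
Write $W=W_1\oplus W_2$ and $N=N_1N_{12}N_2$, where $N_i$ is attached to $(W_i,V)$ and $N_{12}=\mathrm{Hom}(W_2,W_1^*)$. Factor $\cM$ accordingly and apply \eqref{res} to the two outer factors. What remains is an integral over $w_1N_{12}w_1^{-1}\subset L_k$, which involves neither $V$ nor $\sigma$. This gives the first formula.

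The opposite standard operator is the $w$-conjugate of $\cM(\pi_{z^{-1}})$. Hence $r_\sigma(\Pi)^2$ is the value at $\Pi$ of $Q(z)Q(z^{-1})\mu(\pi_z\otimes\sigma)^{-1}$. In the ratio for $\sigma$ and $\sigma_0$, the corank one factors of general linear type cancel.
\end{proof}

\section{Invariants of discrete series II: stability of twisted characters}

We first recall descent. Let $\tY_0$ lie over $Y'\perp J'$, where $Y'$ is regular (possibly of size zero) and $J'$ is symplectic. The perfect group $Sp(J')$ centralizes $\tY_0$. For every $f$ there is $h\in C_c^\infty(\mathfrak{sp}(J'))$ such that $O_f(\tY_0\exp A)=O_h(A)$ for all $A$ with small eigenvalues. We may take $h$ supported on such $A$.

Stable conjugacy of $A$ corresponds to transport. Indeed, $(\tY_0\exp A)^2=\tY_0^2\exp2A$, and $\tY_0^2$ commutes with the general linear group of the space of $J'$.

For small elliptic $A$ there is the finite germ expansion \cite{HC,Ro}
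\begin{equation}\label{germ}
O_h(A)=\sum_{i\ge0}\Gamma_i(A),\qquad\Gamma_i(\varpi^2A)=q^i\Gamma_i(A),\qquad\Gamma_0=c\,h(0),
\end{equation}
where $c\ne0$ does not depend on $A$.

\begin{lemma}\label{local}
\begin{enumerate}[(1)]
\item If $O_f^+=0$, then $\cD_{\one_0}(f)=0$. If $O_f^-=0$, then $\cD_{\one_1}(f)=0$.
\item Let $k=2n+2$ and let $\sigma$ be a discrete series of $G_n^\pm$, $n\ge0$. If $f$ is cuspidal and $O_f$ is stable, then $\cD_\sigma(f)=0$.
\item For every even $k$ there are infinitely many supercuspidal functions $f$ with $\cD_{\one_0}(f)\cD_{\one_1}(f)\ne0$, no two of which act non-trivially in the same irreducible self-dual representation.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Descend at $\tilde J$ and identify $\mathfrak{sp}(J)$ with the symmetric matrices. Then $\cD_{\one_0}(f)$ is a non-zero multiple of $h(0)$, and the first assertion follows from \eqref{germ}.

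The number $\cD_{\one_1}(f)$ is a multiple of $\int_{F^k}h(b\,x\,{}^tx)\,dx$ for some $b\in F^\times$. By Weil's formula this is a multiple of $\int\hat h(S)\gamma(bS)|\det S|^{-1/2}dS$, where $\gamma$ is the Weil index. Consider the zeta integrals
\[\int h(S)\,\mathrm{Hasse}(S)\,\xi(\det S)\,|\det S|^s\,dS,\qquad\xi^2=1 .\]
If $O_h^-=0$, they all vanish, by Weyl's integration formula. For even $k$, Sweet's functional equation \cite[\S2]{Ik} expresses these integrals for $\hat h$ as combinations of those for $h$. So they vanish for $\hat h$ too. (This is also a special case of \cite[Theorem 4.1.3]{KV}, for the endoscopic groups $SO_k$ of $Sp_k$.) Since $\gamma(bS)$ is $\mathrm{Hasse}(S)$ times a function of the discriminant, the second assertion follows.

(2) Use Proposition \ref{geom} and the description of the generic $Y$ in its proof. They show that $\cD_\sigma(f)$ is an absolutely convergent integral of orbital integrals of $f$ at elements $\tY_0\exp A$, with $J'$ binary and $A\in\mathfrak{sl}_2$ regular nilpotent. The descended function $h$ has the same regular orbital integrals as its $GL_2$-conjugates. By their density \cite{HC}, the regular nilpotent orbital integrals of $h$ are all equal. Their sum is a limit of normalized split orbital integrals, and these vanish.

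(3) Choose $b\in\mathfrak{sp}(J)$ with irreducible characteristic polynomial. Let $\mathfrak k=\mathfrak k^+\oplus\mathfrak k^-\subset\mathfrak{gl}_k$, where $2J\mathfrak k^+$ and $2J\mathfrak k^-$ are the symmetric and the skew matrices with entries of valuation at least $-2i$. For large $i$, all elements of $b+\mathfrak k^\perp$ have irreducible characteristic polynomial and the same $|\det|$. For large even $l$, the formula $\psi_l(1+\varpi^lA)=\psi(\tr bA)$ defines a character of the group $1+\varpi^l\mathfrak k$. Put $f_l(x^{-1}\tilde J)=\psi_l(x)$ on this group, extend anti-genuinely, and extend by zero.

The set $b+\mathfrak k^\perp$ meets no proper parabolic subalgebra. So $\psi_l$ is non-trivial on the intersection with the unipotent radical of every proper parabolic subgroup, and $f_l$ is supercuspidal. The number $\cD_{\one_0}(f_l)$ is a positive volume. The number $\cD_{\one_1}(f_l)$ is a non-degenerate Gauss integral over a lattice, which is non-zero for large $i$. If an irreducible representation contained $\psi_l$ and $\psi_{l'}$, a conjugate of $\varpi^{-l}(b+\mathfrak k^\perp)$ would meet $\varpi^{-l'}(b+\mathfrak k^\perp)$. Comparing determinants gives $l=l'$.
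\end{proof}

\begin{theorem}\label{dich}
Let $\Pi$ be a parameter and fix a sign $\pm$. Then either $\Theta_\Pi^\pm=\Theta_\Pi$ or $\Theta_\Pi^\pm=0$.
\end{theorem}

\begin{proof}
Suppose that $\Theta_\Pi^\pm\ne\Theta_\Pi$. Then there is $h$, supported on the elliptic set, with $O_h^\pm=0$ and $\Theta_\Pi(h)=\Theta_\Pi(f_\Pi)$. By Lemma \ref{pseudo}, $\Theta_\pi(f_\Pi)$ equals $\Theta_\pi(h)$ if $\pi$ has the cuspidal support of $\Pi$, and is zero otherwise. We shall deduce that $O^\pm_{f_\Pi}=0$.

Choose a totally imaginary number field $K\supset\mu_m$ with $K_{v_0}=F$, and extend $\omega$ to a Hecke character of finite order. Our construction gives adelic covers, which split over the rational points. Choose finite places $v_1,v_2$ so that $\mathsf S=\{v_0,v_1,v_2\}$ has three different residue characteristics.

Take $f_{v_1}$ supported on forms with irreducible polynomial, with $O^\pm_{f_{v_1}}\neq0$ and $O^\mp_{f_{v_1}}=0$. Take $f_{v_2}$ supercuspidal with $O^\pm_{f_{v_2}}\ne0$, using Lemma \ref{local}(1) and (3). Let $f=\otimes f_v$ have these two components. It acts on the $L^2$-space of $L_k(\mathbb A)$ modulo $GL_k(K)\mathbb R_{>0}$, with image in the cusp forms. Only regular elliptic elements occur in its kernel on the diagonal. Integrating the kernel shows that its trace is
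\[\mathcal T(f)=\sum_Y\mathrm{vol}\big(E^1(K)\backslash E^1(\mathbb A)\big)\,O_f(Y).\]
The sum runs over rational classes that are good at all places. The other classes contribute zero, by Lemma \ref{good}.

\medskip\noindent\emph{Claim 1. With the local averages in $O^\pm$ replaced by sums,
\[\mathcal T(f)=\sum_Pc_P\prod_vO^\pm_{f_v}(Y_P),\]
where $c_P>0$ and $Y_P$ is one rational form with polynomial $P$.}

The rational lifts of $Y$ and $Yc$ satisfy the two conditions that define transport. So the second is the product of the local transports of the first. By class field theory, $E_0^\times/NE^\times$ is the kernel of $\prod\kappa_v$ on the direct sum of the corresponding local groups. Hence the sum of $O_f(Yc)$ over rational $c$ is $\frac12\big(\prod_vO^+_{f_v}(Y)+\prod_vO^-_{f_v}(Y)\big)$. One of the two products vanishes at $v_1$.

\medskip\noindent\emph{Claim 2. If cuspidal automorphic representations $\pi,\pi'$ of $L_k(\mathbb A)$ are isomorphic outside $\mathsf S$, then $\pi_{v_0}$ and $\pi'_{v_0}$ have the same cuspidal support.}

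Let $\rho$ be a cuspidal representation of some $L_d$. By Poincar\'e series, an unramified twist of $\rho$ is the component at $v_0$ of a cuspidal automorphic $\tau$. The composite of the two opposite global intertwining operators for $\tau|\det|^s\otimes\pi$ is the identity \cite[IV.1.10]{MW}. The factors outside $\mathsf S$ are the same for $\pi$ and $\pi'$. Therefore
\[\prod_{v\in\mathsf S}\frac{\mu(\tau_v|\det|^s\otimes\pi_v)}{\mu(\tau_v|\det|^s\otimes\pi'_v)}=1 .\]
The three factors are rational functions of $p_v^{-s}$ for different primes $p_v$, so each is constant. The divisor of $\mu(\rho|\det|^s\otimes\pi_{v_0})$ is the convolution of the cuspidal support of $\pi_{v_0}$ on the line of $\rho$ with $2[0]-[s_\rho]-[-s_\rho]$. This convolution is injective on finite divisors, and the claim follows.

\medskip
Take $f_{v_0}=h$. By Claim 1, $\mathcal T(f)=0$ for all choices of the components outside $\mathsf S$. By linear independence of twisted characters, $h\otimes f_{v_1}\otimes f_{v_2}$ has trace zero on the multiplicity space of every self-dual representation of $L_k(\mathbb A^{\mathsf S})$. By Claim 2, only one cuspidal support at $v_0$ occurs in such a space. So the trace remains zero when $h$ is replaced by $f_\Pi$. Thus $\mathcal T(f)=0$ whenever $f_{v_0}=f_\Pi$.

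Suppose that $O^\pm_{f_\Pi}\ne0$. By Lemma \ref{good} and weak approximation, there is a rational $m$-th power $Y$ with $O^\pm_{f_v}(Y)\ne0$ for all $v\in\mathsf S$. It is good everywhere. Choose the other $f_v$ with $O^\pm_{f_v}(Y)\neq0$. The unit element has this property at almost every $v$, because the integral forms with a given polynomial, separable modulo $v$, make up one integral class. Shrink the support at one place so that only $P_Y$ contributes. Claim 1 then gives $\mathcal T(f)\ne0$, a contradiction.
\end{proof}

\begin{corollary}\label{types}
\begin{enumerate}[(1)]
\item If $\Pi$ is symplectic, then $\Theta_\Pi$ is stable and non-zero. If $\Pi$ is orthogonal, then $\Theta_\Pi$ is antistable and non-zero.
\item A self-dual discrete series is symplectic or orthogonal, and not both. The type of $\delta(\rho,a)$ alternates with $a$.
\item $L_2$ has infinitely many cuspidal representations of each type.
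\item If $|\Pi|=2n+2$ and $\Theta_\Pi$ is stable, then $\Pi\not\subset\cP(\sigma)$ for every discrete series $\sigma$ of $G_n^\pm$.
\end{enumerate}
\end{corollary}

\begin{proof}
In the range \eqref{range}, Proposition \ref{spec} shows that $\cD_\sigma(f_\Pi)\ne0$ if and only if $\Pi\subset\cP(\sigma)$. So (1) follows from Lemma \ref{local}(1) and Theorem \ref{dich}, and (4) follows from Lemma \ref{local}(2). Part (3) follows from Lemma \ref{local}(3) and Proposition \ref{spec}.

By (1), no $\delta$ has both types. By Lemma \ref{calc}(1), the two progressions $2x(\rho,\one_i)+1+2\mathbb Z_{\ge0}$, $i=0,1$, must then cover the positive integers. Hence $\{x(\rho,\one_0),x(\rho,\one_1)\}=\{0,\frac12\}$, which gives (2).
\end{proof}

\section{Classification of discrete series}

\begin{lemma}\label{upper}
Let $\sigma$ be a discrete series of $G_n^\pm$, $n\geq0$. The total size of $\Jord(\sigma)$ is at most $2n$, and $\cP(\sigma)$ contains every orthogonal discrete series. Theorem \ref{main}(5) holds.
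\end{lemma}

\begin{proof}
We show by induction on $l$, for all $n$ and $\sigma$, that no $\Pi\subset\Jord(\sigma)$ has size $2n+2+2l$. The case $l=0$ is Corollary \ref{types}(1) and (4). It implies that $\Jord(\sigma)$ has at most $n$ members of size $2$.

Suppose that such a $\Pi$ exists with $l>0$. Choose a symplectic cuspidal $\rho\notin\Jord(\sigma)$ of size $2$, no twist of which occurs in the cuspidal support of $\sigma$ or of $\Pi$. Then $\mu(\rho_x\otimes\sigma)$ has no real zero or pole. Consider the standard module $\delta(\rho,2)|\det|^{s_\rho/2}\rtimes\sigma$. Its $\mu$-function has a pole, coming from $\mu(\rho_1\otimes\rho_0)$, so it is reducible.

By the geometric lemma, the constituents $\rho_x\otimes\rho_{x'}\otimes\sigma$ of its Jacquet module have
\[(x,x')=(1,0),\ (1,0),\ (0,1),\ (0,-1).\]
The Langlands quotient embeds in $\rho_0\times\rho_{-1}\rtimes\sigma\cong\rho_0\times\rho_1\rtimes\sigma$, so it contains the last two. Let $\sigma'$ be another irreducible subquotient. Twists of $\rho$ commute with the other cuspidal factors, so every cuspidal exponent of $\sigma'$ is a shuffle of $(1,0)$ with an exponent of $\sigma$. By Casselman's criterion, $\sigma'$ is a discrete series of $G_{n+4}^\pm$. By Lemma \ref{calc}(2), $\Jord(\sigma')$ contains $\Pi\cup\{\delta(\rho,3)\}$. This set has size $2(n+4)+2+2(l-1)$, contrary to the induction hypothesis.

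Now let $\rho$ be any self-dual cuspidal representation. Since $\Jord(\sigma_c)$ is finite, Lemma \ref{calc}(1) shows that $2x(\rho,\sigma_c)+1$ is an integer, of the parity for which $\delta(\rho,a)$ is symplectic. This gives Theorem \ref{main}(5). It also gives $p_{\sigma_c}(a)=1$ for all $a$ of the other parity. For these $a$, Lemma \ref{calc}(2) implies $n_\rho(\frac{a-1}2)\le n_\rho(\frac{a+1}2)$. As $n_\rho$ has finite support, these numbers vanish, and $p_\sigma(a)=1$.
\end{proof}

For a large integer $r$, the alternating sum of the idempotents of the lifted Moy--Prasad subgroups of depth $r+$ is a Bernstein projector $\mathcal E_r$ of $G_n^e$ \cite{MS,BKV}. Put
\[v_r^e=\sum_{\mathcal E_r(\sigma)=1}d(\sigma)\Theta_\sigma .\]
This is a finite sum over discrete series, and each $\sigma$ occurs in it for large $r$. By the Plancherel formula, $v_r^e=\mathcal E_r$ on the elliptic set.

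The alternating sum is the same as for the linear group. So \cite[\S\S1, 8]{BKV} applies: $v_r^e$ is supported on $\Omega\exp(\mathfrak g_{r+})$, the function $v_r^e(\exp B)$ is the Fourier transform of the characteristic function of $\mathfrak g^*_{-r}$, and this function is stable. By Lemma \ref{norm}, $v_r^e$ is the restriction to $\{\se=e\}$ of a stable function on $T_{2n}$. Moreover
\begin{equation}\label{vr}
v^e_{r+2}(\exp\varpi^2B)=q^{2\dim\mathfrak g}\,v_r^e(\exp B),\qquad\int_{\mathrm{ell}}|D|\,v_r^e(\exp B)=(-1)^ne\,d(\mathrm{St}^e).
\end{equation}
The second formula can be checked on the linear group, where the Steinberg character equals $(-1)^ne$ on the elliptic set.

Let $\Sigma$ be a symplectic parameter of size $2n$, and descend $f_\Sigma$ at $\tilde J$. The term $\Gamma_0$ of \eqref{germ} is non-zero, because $\cD_{\one_0}(f_\Sigma)\ne0$. By Lemma \ref{norm}, \eqref{germ} and \eqref{vr},
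\begin{equation}\label{exppoly}
\langle v^e_{r+2j},\Theta_\Sigma\rangle=(-1)^ne\,d(\mathrm{St}^e)\,\Gamma_0+\sum_{i>0}C_i\,q^{ij}\qquad(j\ge0).
\end{equation}
This is non-zero for some $j$. By \eqref{pair}, we conclude:
\begin{equation}\label{exist}
\text{each of $G_n^+$ and $G_n^-$ has a discrete series $\sigma$ with $\Sigma\subset\Jord(\sigma)$.}
\end{equation}

\begin{theorem}\label{dim}
If a parameter $\Pi$ is not symplectic, then $\Theta_\Pi^+=0$. If $\sigma$ is a discrete series of $G_n^\pm$, then $\Sigma=\Jord(\sigma)$ has size $2n$, and
\begin{equation}\label{stable}
\Theta_\sigma^+=2^{-\#\Sigma}\langle\Theta_\sigma,\Theta_\Sigma\rangle\,\Theta_\Sigma\neq0 .
\end{equation}
\end{theorem}

\begin{proof}
Let $\Pi$ be a non-symplectic parameter of size $2n$. Its symplectic members have total size at most $2n-2$. By Corollary \ref{types}(3), they lie in a symplectic parameter of size $2n-2$. By \eqref{exist} and Lemma \ref{upper}, $\Pi\subset\cP(\sigma')$ for some discrete series $\sigma'$ of $G_{n-1}^+$; for $n=1$ take $\sigma'=\one_1$. So $\Theta_\Pi$ is not stable, by Corollary \ref{types}(4). Theorem \ref{dich} gives $\Theta_\Pi^+=0$.

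For large $r$ we have $\langle\Theta_\sigma,v_r^{e(\sigma)}\rangle=d(\sigma)$, and hence $\Theta_\sigma^+\neq0$. Take stable parts in \eqref{expand}. Only symplectic parameters $\Pi\subset\Jord(\sigma)$ of size $2n$ remain, so at least one exists. By Lemma \ref{upper} it is all of $\Jord(\sigma)$. The coefficient in \eqref{stable} comes from \eqref{pair}.
\end{proof}

This proves Theorem \ref{main}(1). Pair \eqref{stable} with $\Theta_{\Sigma'}$ for a symplectic $\Sigma'$, and use \eqref{pair} and \eqref{exist}. It follows that the $\Theta_\Sigma$, for symplectic $\Sigma$, are orthogonal, with $\langle\Theta_\Sigma,\Theta_\Sigma\rangle=2^{\#\Sigma}$.

\begin{lemma}\label{packet}
Let $\Sigma$ be a symplectic parameter of size $2n$.
\begin{enumerate}[(1)]
\item The set $\cA(\Sigma)$ is finite. For each $e$, the restriction of $\Theta_\Sigma$ to $\{\se=e\}$ is a non-zero multiple of $\sum_{\sigma\in\cA(\Sigma),\,e(\sigma)=e}d(\sigma)\Theta_\sigma$.
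\item Let $\sigma,\sigma_0\in\cA(\Sigma)$ and let $\rho$ be self-dual cuspidal. Then $\mu(\rho_x\otimes\sigma_0)/\mu(\rho_x\otimes\sigma)$ is a positive constant $C_\rho$, independent of $x\in\mathbb C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $v_r^e=\sum_\Sigma u_\Sigma$, grouping the terms by their Jordan blocks. Let $\mathsf p\Phi=(1+e\se)\Phi^+$ be the orthogonal projection of functions on $\{\se=e\}$ to restrictions of stable functions. The $u_\Sigma$ are orthogonal. So are the $\mathsf pu_\Sigma$, since by \eqref{stable} they are multiples of the restrictions of the $\Theta_\Sigma$. From $\mathsf pv_r^e=v_r^e$ we get $\sum\|\mathsf pu_\Sigma\|^2=\sum\|u_\Sigma\|^2$. Thus $u_\Sigma=\mathsf pu_\Sigma$ for all large $r$. Together with \eqref{exist} and the linear independence of characters, this proves (1).

(2) Sum Lemma \ref{calc}(2) with weights $a|\rho|$ over all symplectic $\delta(\rho,a)$. We find that $|\Jord(\sigma)|-|\Jord(\sigma_c)|$ is the total size of those $\tau_i,\tau_i^\theta$ which have the form $\rho_x$, with $\rho$ self-dual and $2x+1$ an integer of symplectic parity. By the dimension relation for $\sigma$ and $\sigma_c$, these are all the $\tau_i,\tau_i^\theta$. With Theorem \ref{main}(5), this shows that all zeros and poles of $\mu(\,\cdot\otimes\sigma)$ on cuspidal representations lie at points $\rho_x$ with $\rho$ self-dual and $x\in\frac12\mathbb Z$. The same holds for $\sigma_0$. Since $\cP(\sigma)=\cP(\sigma_0)$, Lemma \ref{calc}(3) shows that the ratio has no zeros or poles. It is even in $x$ and positive on the unitary axis, so it is a positive constant.
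\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)--(4)]
Fix $\sigma_0\in\cA(\Sigma)$ with $e(\sigma_0)=1$. For $\sigma\in\cA(\Sigma)$, let $\eta=r_\sigma/r_{\sigma_0}$ be as in Lemma \ref{mult}, and put $b_\sigma(\Pi)=\langle\Theta_\sigma,\Theta_\Pi\rangle$. By Lemmas \ref{mult} and \ref{packet}(2),
\begin{equation}\label{square}
\eta(\Pi)^2=\prod_{\delta(\rho,a)\in\Pi}C_\rho^{\,a} .
\end{equation}
In particular $\eta$ is real.

\medskip\noindent\emph{Claim 1. There is $\lambda\in\mathbb R^\times$ such that $\eta(\Sigma)=e(\sigma)\lambda^n$, and $\eta(\Pi')=\lambda^{|\Pi'|/2}$ for all orthogonal parameters $\Pi'$ of size at most $2n$.}

If $|\Pi'|=2n$, then $\se\,\Theta_{\Pi'}$ is stable, and \eqref{stable} gives
\[b_\sigma(\Pi')=e(\sigma)\langle\Theta_\sigma^+,\se\,\Theta_{\Pi'}\rangle=e(\sigma)\,2^{-t}\,b_\sigma(\Sigma)\,\langle\Theta_\Sigma,\se\,\Theta_{\Pi'}\rangle .\]
Divide by the same identity for $\sigma_0$ and use \eqref{pair}. We get $\eta(\Pi')=e(\sigma)\eta(\Sigma)$, independently of $\Pi'$. There are infinitely many orthogonal representations of size $2$. By multiplicativity, $\eta$ takes one value $\lambda$ on all of them. Any smaller $\Pi'$ can be completed to size $2n$ by adding such representations, and the claim follows.

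\medskip
For $\delta\in\Sigma$ define
\[\epsilon_\sigma(\delta)=\eta(\delta)\,\lambda^{-|\delta|/2},\]
and for $I\subset\Sigma$ put $\epsilon_\sigma(I)=\prod_{\delta\in I}\epsilon_\sigma(\delta)$. By Claim 1, $\epsilon_\sigma(\Sigma)=e(\sigma)$.

\medskip\noindent\emph{Claim 2. $\epsilon_\sigma(\delta)=\pm1$.}

Let $\delta=\delta(\rho,a)$ with $|\rho|\le n$. There is an orthogonal parameter of size at most $2n$ supported on the twists of $\rho$. If $\rho$ is symplectic, take $\{\delta(\rho,2)\}$. If $\rho$ is orthogonal of even size, take $\{\rho\}$. If $|\rho|$ is odd, take $\rho$ together with its other self-dual unramified twist. Claim 1 and \eqref{square} now give $C_\rho=|\lambda|^{|\rho|}$, and so $\epsilon_\sigma(\delta)^2=1$. At most one member of $\Sigma$ has $|\rho|>n$, and for it the claim follows from $\epsilon_\sigma(\Sigma)=\pm1$.

\medskip
Every parameter of size $2n$ in $\cP(\sigma)$ has the form $I\cup\Pi'$, with $I\subset\Sigma$ and $\Pi'$ orthogonal. For such a parameter
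\begin{equation}\label{ratio}
r_\sigma(I\cup\Pi')=\lambda^n\epsilon_\sigma(I)\,r_{\sigma_0}(I\cup\Pi').
\end{equation}

\noindent\emph{Claim 3. The map $\sigma\mapsto\epsilon_\sigma$ is injective.}

Suppose that $\epsilon_\sigma=\epsilon_{\sigma'}$. By \eqref{ratio} and \eqref{expand}, the characters $\Theta_\sigma$ and $\Theta_{\sigma'}$ are proportional on the elliptic set. Hence $\sigma\cong\sigma'$, by (a).

\medskip\noindent\emph{Claim 4. The map $\sigma\mapsto\epsilon_\sigma$ is surjective, and $|b_\sigma(\Sigma)|=1$.}

By Lemma \ref{packet}(1),
\begin{equation}\label{sum}
\Theta_\Sigma=\sum_{\sigma\in\cA(\Sigma)}\overline{b_\sigma(\Sigma)}\,\Theta_\sigma .
\end{equation}
In particular $\sum_\sigma|b_\sigma(\Sigma)|^2=2^t$. For $I\subsetneq\Sigma$, choose an orthogonal $\Pi'$ of size $2n-|I|$. By Theorem \ref{dim}, $\langle\Theta_\Sigma,\Theta_{I\cup\Pi'}\rangle=0$. By \eqref{sum}, \eqref{pair} and \eqref{ratio}, this says that
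\[\sum_{\sigma\in\cA(\Sigma)}|b_\sigma(\Sigma)|^2\,\epsilon_\sigma(\Sigma\setminus I)=0 .\]
Consider the measure on $\{\pm1\}^\Sigma$ that gives mass $|b_\sigma(\Sigma)|^2$ to $\epsilon_\sigma$. It has total mass $2^t$, and all its non-trivial Fourier coefficients vanish. So it is the counting measure. With Claim 3, this proves Claim 4 and part (2).

\medskip
By Lemma \ref{packet}(1) and \eqref{sum}, the number $\overline{b_\sigma(\Sigma)}/d(\sigma)$ depends only on $e(\sigma)$. By Claim 4, the numbers $d(\sigma)=d_e$ and $b_\sigma(\Sigma)=b_e$ therefore depend only on $e=e(\sigma)$. For large $r$, the left side of \eqref{exppoly} is the constant $2^{t-1}d_eb_e$. Hence
\[2^{t-1}d_eb_e=(-1)^ne\,d(\mathrm{St}^e)\,\Gamma_0 .\]
Taking absolute values gives (4). It follows that $b_-=-b_+$. Now \eqref{sum} and Corollary \ref{types}(1) give (3).
\end{proof}

\end{document}
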